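\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
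\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}

\title[Seshadri constants and syzygies of abelian varieties]{An asymptotically optimal Seshadri criterion for syzygies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C20, 14K99, 13D02}
\keywords{Abelian variety, Syzygy, Seshadri constant, M-regularity}

\begin{document}

\begin{abstract}
R.~Lazarsfeld, G.~Pareschi and M.~Popa prove that an ample line bundle on a complex abelian variety of dimension $g$ satisfies property $(N_p)$ if its Seshadri constant exceeds $g(p+2)$.
We replace this bound by $p+o(p)$, where the error depends only on $g$ and $p$.
The coefficient of $p$ is optimal in every dimension.
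As an application, we prove the conjecture of Pareschi and Popa on syzygies and the M-regularity index for all $p$ larger than an explicit polynomial in $g$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are defined over $\C$.
Let $X$ be an abelian variety of dimension $g$.
Property $(N_p)$ for an ample line bundle on $X$ says that it defines a projectively normal embedding whose minimal resolution is linear for $p$ steps (see \S\ref{subsec_Np}).
For powers of a line bundle, the basic results are the following.

\begin{thm}[{\cite{Par00}, \cite[Theorem 6.2]{PP04}}]\label{thm_PP}
Let $A$ be an ample line bundle on $X$.
\begin{enumerate}
\item $A^n$ satisfies $(N_p)$ for $n\geq p+3$.
\item If $A$ has no base divisor and $p\geq 1$, the same holds for $n\geq p+2$.
\end{enumerate}
\end{thm}

G.~Pareschi and M.~Popa regard these statements as the first two members of a sequence.
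They define the \emph{M-regularity index} $m(A)$ as the largest $m$ for which $A\otimes\cI_{z_1}\cdots\cI_{z_m}$ is M-regular for all $z_1,\dots,z_m\in X$, with repetitions allowed.
The inequality $m(A)\geq 1$ means that $A$ has no base divisor, so Theorem~\ref{thm_PP} is the case $m\leq1$ of their conjecture:

\begin{conj}[{\cite[Conjecture 6.4]{PP04}}]\label{conj_PP}
Let $p\geq m\geq 0$. If $A$ is ample and $m(A)\geq m$, then $A^n$ satisfies $(N_p)$ for $n\geq p+3-m$.
\end{conj}

They point out that their method does not reach any $m\geq 2$, and the problem is raised again by A.~Ito in \cite[Remark 6.4]{Ito21}.

There are also criteria for a line bundle $L$ which need not be a power.
Let $l$ be its numerical class and let
\[
\ep(L)=\max\{t\geq 0\mid \sigma^*L-tE \text{ is nef}\}
\]
be its \emph{Seshadri constant}, where $\sigma$ is the blow-up of the origin $o\in X$ with exceptional divisor $E$.

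\begin{thm}\label{thm_known}
An ample line bundle $L$ on $X$ satisfies $(N_p)$ in each of the following cases.
\begin{enumerate}
\item \textup{(\cite[Theorem A]{LPP11})} $\ep(L)>g(p+2)$.
\item \textup{(\cite[Section 8]{JP20}, \cite[Theorem 1.1]{Cau20}, \cite[Theorem 1.5]{Ito21})} The $\Q$-twisted sheaf $\cI_o\langle\frac{1}{p+2}l\rangle$ is IT(0), or it is M-regular and $p\geq 1$.
\end{enumerate}
\end{thm}

Related criteria in terms of the degrees of abelian subvarieties are proved in \cite{KL19}, \cite{LSW26} for surfaces, in \cite{Ito20} for threefolds, and in \cite{Jia20} in any dimension.

By \cite[Theorem 7.4]{PP11} (see also \cite[Proposition 5.3]{Ito21}), we have
\begin{equation}\label{eq_m_ep}
\ep(A)\geq m(A).
\end{equation}
Thus it is the factor $g$ in Theorem~\ref{thm_known}~(1) which stands in the way of an application to Conjecture~\ref{conj_PP}.
Part (2) does not remove such a factor.
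Indeed, its hypothesis forces $(L^g)>g!\,(p+2)^g$ by \cite[Remark 6.4]{Ito21}.
A very general polarized abelian variety satisfies $\ep(L)\geq\frac14(L^g)^{1/g}$ by \cite{Laz96}, \cite{Bau98}, and for it (2) applies only if $\ep(L)>\frac14(g!)^{1/g}(p+2)$.

Our main result shows that the coefficient of $p$ can be taken arbitrarily close to one, whatever the dimension.

\begin{thm}\label{thm_main}
Let $L$ be an ample line bundle on an abelian variety of dimension $g$. Let $p\geq0$ be an integer and $0<\eta\leq 1$.
\begin{enumerate}
\item If $\ep(L)>(1+\eta)p+(8g)^{17}\eta^{-15}$, then $L$ satisfies $(N_p)$.
\item More generally, if $r\geq 0$ and $\ep(L)>(1+\eta)\frac{p}{r+1}+(8g)^{17}\eta^{-15}$, then $L$ satisfies $(N_p^r)$.
\end{enumerate}
\end{thm}

The proof gives a bound of the form $p+O_g(p^{14/15})$ in (1), see Remark~\ref{rem_error}.
On the other hand, in every dimension there are line bundles with $\ep(L)=p+2$ which fail $(N_p)$, see Example~\ref{ex_sharp}.
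Since a $k$-jet ample line bundle has $\ep(L)\geq k$, the theorem also shows that $k$-jet ampleness implies $(N_p)$ for $p\leq k-o(k)$, uniformly on all abelian varieties of a given dimension.

For Conjecture~\ref{conj_PP}, we find that the bound on $p$ is governed by the product $nm$ rather than the sum $n+m$.

\begin{thm}\label{thm_conj}
Let $A$ be an ample line bundle on an abelian variety of dimension $g$.
\begin{enumerate}
\item For $0<\eta\leq1$, the power $A^n$ satisfies $(N_p)$ if $n\cdot m(A)>(1+\eta)p+(8g)^{17}\eta^{-15}$.
\item Conjecture~\ref{conj_PP} holds for all $m$ and $n$ if $p\geq(8g)^{17}$.
\end{enumerate}
\end{thm}

Both theorems come from an estimate for tensor powers of the kernel bundle $M_L$ of the evaluation map $H^0(L)\otimes\cO_X\to L$.
This estimate is asymptotically sharp for every polarized abelian variety.

\begin{thm}\label{thm_kernel}
Let $q\geq 7g$ be an integer and let $L$ be an ample line bundle on $X$ with $\ep(L)>6g^2q^{15}$. Let $k\geq1$ be an integer and $x\in\Q$.
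\begin{enumerate}
\item If $x\,\ep(L)>\bigl(1+\frac{7g}{q}\bigr)k+7gq^2$, then $M_L^{\otimes k}\langle xl\rangle$ is IT(0).
\item If $M_L^{\otimes k}\langle xl\rangle$ is IT(0), then $x\,\ep(L)\geq k$.
\end{enumerate}
\end{thm}

Let us describe the proof.
The arguments behind Theorem~\ref{thm_known} estimate one factor of $M_L^{\otimes k}$ at a time.
We estimate $q^3$ factors at a time, as suggested by a theorem of L.~Ein, R.~Lazarsfeld and D.~Yang \cite{ELY16}.
They show that if a line bundle $B$ separates enough jets, then its weight one syzygies with respect to any sufficiently positive $L$ vanish.
Their proof uses Serre vanishing on a power of the variety, so it does not bound the required positivity of $L$.
For Conjecture~\ref{conj_PP} such a bound is essential, since $L$ may be just $A^3$.
Moreover, our $B$ is a small fraction of $L$.
It becomes a line bundle only after an isogeny whose degree is not bounded in terms of $g$ and $q$, so the bound must not involve $h^0(B)$.

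We obtain such a bound in three steps.
First we separate finitely many points by a short version of the argument of Angehrn and Siu \cite{AS95}.
Next, a dimension count in the style of Siegel's lemma gives separating sections whose degree in the moving points is controlled.
These sections yield a divisor of controlled class which annihilates the relevant cohomology.
Finally we filter by the jumping numbers of this divisor and use induction on the dimension.

\begin{rem}
We do not prove Conjecture~\ref{conj_PP} in full.
In each dimension, Theorem~\ref{thm_conj} leaves out the finitely many pairs $(m,p)$ with $2\leq m\leq p<(8g)^{17}$.
No attempt has been made to optimize the exponents.
Characteristic zero is used through the Kawamata--Viehweg vanishing theorem and resolution of singularities.
\end{rem}

Section~\ref{sec_pre} collects the known results that we use.
The three steps above are carried out in Sections~\ref{sec_points}, \ref{sec_families} and \ref{sec_vanishing}.
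In Section~\ref{sec_Np}, we deduce Theorems~\ref{thm_kernel}, \ref{thm_main} and \ref{thm_conj}.

\section{Preliminaries}\label{sec_pre}

We keep an abelian variety $X$ of dimension $g$ fixed.
We write $\mu_b$ for multiplication by an integer $b$, and $\cI_\xi$ for the ideal sheaf of a point or a finite set $\xi\subset X$.
Numerical classes are written additively, and $\equiv$ denotes numerical equivalence.
We write $D\leq D'$ if $D'-D$ is nef.

\subsection{Properties $(N_p)$ and $(N_p^r)$}\label{subsec_Np}

Let $L$ be a basepoint free ample line bundle, and let $E_\bullet$ be the minimal graded free resolution of $\bigoplus_{n\geq0}H^0(L^n)$ over $\Sym H^0(L)$.
Following \cite{Par00}, $L$ satisfies $(N_p^r)$ if $E_i$ is generated in degrees at most $i+1+r$ for $0\leq i\leq p$.
Property $(N_p)$ is $(N_p^0)$.
We use the following standard criterion.

\begin{prop}[{\cite[Proposition 6.3]{PP04}, \cite[Section 4]{Cau20}}]\label{prop_criterion}
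If $H^1(X,M_L^{\otimes k}\otimes L^h)=0$ for $1\leq k\leq p+1$ and $h\geq r+1$, then $L$ satisfies $(N_p^r)$.
\end{prop}

\subsection{$\Q$-twisted sheaves}

For a coherent sheaf $\cF$ on an abelian variety, consider the loci $\{P\in\Pic^0\mid H^i(\cF\otimes P)\neq0\}$ for $i>0$.
The sheaf is \emph{IT(0)} if all of them are empty, and \emph{M-regular} if the $i$-th one has codimension greater than $i$ for every $i>0$.
For $x=a/b$ with $b>0$, the $\Q$-twisted sheaf $\cF\langle xl\rangle$ has one of these properties if $\mu_b^*\cF\otimes L^{ab}$ has it.
This depends only on $x$ and $l$ \cite{JP20}.

\begin{prop}[{\cite[Proposition 3.1, Theorem 4.1]{PP11}, \cite[Proposition 3.4]{Cau20}}]\label{prop_tensor}
Let $\cE$ be a locally free sheaf and $\cF$ a coherent sheaf on an abelian variety.
\begin{itemize}
\item[(i)] If $\cE\langle xl\rangle$ and $\cF\langle x'l\rangle$ are IT(0), then so is $(\cE\otimes\cF)\langle(x+x')l\rangle$.
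In particular, IT(0) is preserved by tensoring with an ample line bundle and by increasing the twist.
\item[(ii)] If $\cE$ is IT(0), then $\cE$ is nef.
\end{itemize}
\end{prop}

\subsection{Multiplier ideals}\label{subsec_multiplier}

We refer to \cite[Chapter 9]{Laz04} for multiplier ideals and vanishing theorems.
Let $A$ be an ample line bundle on $X$.
We say that a nonzero ideal $\fa\subset\cO_X$ has \emph{$A$-degree at most $a$} if $a\sigma^*A-F$ is nef, where $\sigma$ is a log resolution on which $\fa$ generates $\cO(-F)$.
This holds for the base ideal of a nonzero subspace of $H^0(A^a)$.
If $\fa_i$ has $A$-degree at most $a_i$ and $c_i\in\Q_{\geq0}$, then the Nadel vanishing theorem says that
\begin{equation}\label{eq_Nadel}
A^t\otimes\cJ(\fa_1^{c_1}\cdots\fa_s^{c_s})\ \text{ is IT(0) for every integer } t>\textstyle\sum_i c_ia_i .
\end{equation}
We also use the semicontinuity of multiplier ideals \cite[\S9.5.D]{Laz04} in the following form.
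Let $C\subset X$ be an irreducible curve and $c,c'\in\Q_{\geq0}$.
If $\cJ(\fa^c\cI_w^{c'})\subset\cI_w$ for general $w\in C$, then the same inclusion holds for every $w\in C$.

\subsection{Classes on powers of $X$}\label{subsec_classes}

Let $y_0,\dots,y_k\colon X^{k+1}\to X$ be the projections.
For an integral linear combination $\psi$ of the $y_i$, let $[\psi]$ be the numerical class of $\psi^*A$.
It is nef, and by the theorem of the cube it is a quadratic form in the coefficients of $\psi$.
Expanding $[y_0+\rho y_i]$ and $[y_i+y_j]$, we obtain
\begin{equation}\label{eq_quadratic}
\rho[y_0-y_i]\leq(\rho+1)[y_0]+\rho(\rho+1)[y_i],
\qquad
[y_i-y_j]\leq2[y_i]+2[y_j]
\end{equation}
for every integer $\rho\geq0$.

\section{Separation of points}\label{sec_points}

In Sections~\ref{sec_points}--\ref{sec_vanishing} we fix an ample line bundle $A$ on $X$ and a finite subgroup $G\subset X$ with ideal sheaf $\cI=\cI_G$, and we assume the following:
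\begin{itemize}
\item[(A1)] $A$ is isomorphic to each of its translates by elements of $G$.
\item[(A2)] $\cI$ has $A$-degree at most $1/e$ for some rational number $e>1$.
\end{itemize}
In the application, $G=\ker\mu_b$ and $A$ is the pullback of a fraction of $L$.
None of the bounds below depends on $|G|$.
By translation, (A2) also holds for the ideal of any coset of $G$.

\begin{lem}\label{lem_jets}
Let $\nu\geq1$ and $z\in X$.
\begin{itemize}
\item[(i)] $\cI_{z+G}^\nu\otimes A^t$ is IT(0) for $t\geq\nu+g-1$. In particular, $A^t$ is basepoint free for $t\geq g$.
\item[(ii)] If $z\notin G$, some section of $\cI^\nu\otimes A^{\nu+2g-1}$ does not vanish at $z$.
\end{itemize}
\end{lem}

\begin{proof}
Apply \eqref{eq_Nadel} to $\cJ(\cI_{z+G}^{\nu+g-1})=\cI_{z+G}^\nu$ for (i), and to $\cJ(\cI^{\nu+g-1}\cI_{z+G}^g)=\cI^\nu\cI_{z+G}$ for (ii).
\end{proof}

The same argument separates $s$ cosets by sections of $A^{gs}$.
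The next proposition removes the factor $g$ from the leading term.
Set
\begin{equation}\label{eq_theta}
\theta(s)=s+g\bigl(\lceil\sqrt{2s}\,\rceil+g-1\bigr)\leq s+g\sqrt{2s}+g^2 .
\end{equation}

\begin{prop}\label{prop_points}
Let $s\geq1$ and let $\xi$ be a union of at most $s$ cosets of $G$.
Then the restriction map $H^0(A^{\theta(s)})\to H^0(A^{\theta(s)}|_\xi)$ is surjective.
\end{prop}

\begin{proof}
If $g=1$, then $\deg A>|G|$ by (A2) and the assertion is clear.
Assume $g\geq2$ and $\xi\neq\emptyset$.
By induction on the number of cosets, it is enough to find one coset in $\xi$ on which sections of $A^{\theta(s)}$ vanishing on the rest of $\xi$ take arbitrary values.

Put $j=\lceil\sqrt{2s}\,\rceil$ and $B=A^{j+g-1}$.
Let $\fb\subset\cI_\xi$ be the base ideal of $H^0(B\otimes\cI_\xi)\subset H^0(B)$, and let $Z$ be the subscheme it defines.
By (A1), $Z$ is $G$-invariant.
We claim that $\dim Z\leq1$.
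The map $H^0(B)\to H^0(B|_Z)$ is zero on $H^0(B\otimes\cI_\xi)$, so its rank is at most $s|G|$.
If $Z$ had dimension at least two at a point $z$, then $\cO_Z/\cI_{z+G}^j\cO_Z$ would have length at least $|G|\,j(j+1)/2>s|G|$.
But $H^0(B)$ surjects onto $B\otimes\cO_Z/\cI_{z+G}^j\cO_Z$ by Lemma~\ref{lem_jets}~(i).
This proves the claim. In particular $\fb\neq0$.

Let $c\leq g$ be the largest of the log canonical thresholds of $\fb$ at the points of $\xi$.
We show that for sufficiently small rational $\kappa>0$,
\begin{equation}\label{eq_J}
\cJ:=\cJ(\fb^{c-\kappa}\cI_\xi^{e})\subset\cI_\xi .
\end{equation}
Fix $z\in\xi$.
On a log resolution of $\fb$ there is a prime divisor $E$ whose image $C\subset Z$ contains $z$ and whose log discrepancy $a(E)$ is at most $c\ord_E\fb$.
Take $\kappa$ with $\kappa\ord_E\fb\leq e-1$.
If $C=\{z\}$, then $\ord_E\cI_z\geq1$, and $E$ shows that $\cJ\subset\cI_z$.
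Otherwise $C$ is a curve.
For general $w\in C$, blow up a component of the fiber of $E\to C$ over $w$.
This component has codimension two and lies on no exceptional divisor other than $E$.
The resulting divisor $E'$ has center $w$ and satisfies
\[
(c-\kappa)\ord_{E'}\fb+e\ord_{E'}\cI_w\geq a(E)-(e-1)+e=a(E)+1=a(E').
\]
Hence $\cJ(\fb^{c-\kappa}\cI_w^e)\subset\cI_w$ for general $w\in C$.
By semicontinuity this also holds for $w=z$, and \eqref{eq_J} follows.

Now let $z\in\xi$ be a point at which the threshold equals $c$.
Then $\cJ(\fb^{c-\kappa})$ is trivial near $z+G$, so the points of $z+G$ are isolated in the support of $\cO_X/\cJ$.
Since $(c-\kappa)(j+g-1)+s<\theta(s)$, we have $H^1(A^{\theta(s)}\otimes\cJ)=0$ by \eqref{eq_Nadel}.
Thus every section of $A^{\theta(s)}\otimes\cO_X/\cJ$ supported on $z+G$ lifts to $X$.
By \eqref{eq_J}, the coset $z+G$ has the required property.
\end{proof}

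\section{Separation of points in families}\label{sec_families}

Let $k\geq1$, and set $U=X^k$ and $H=A^{\boxtimes k}$.
We use the coordinates $(y_0,y_1,\dots,y_k)$ on $X\times U$, so that $H\equiv[y_1]+\dots+[y_k]$.

Let $f\colon Y\to U$ be a morphism from a smooth irreducible projective variety.
We denote its components again by $y_1,\dots,y_k$, and we often omit the pullback of line bundles from $U$ to $Y$ and from $X\times U$ to $X\times Y$.
The morphisms
\[
\delta_i=y_0-y_i\colon X\times Y\to X\qquad(1\leq i\leq k)
\]
are smooth.
For $\gamma\in G$, put $Z_{i,\gamma}=\delta_i^{-1}(\gamma)\simeq Y$.
The disjoint union $Z_i=\bigsqcup_{\gamma\in G}Z_{i,\gamma}$ has ideal sheaf $\delta_i^*\cI$.

The point of the following lemma is that the exponent $n$ is independent of $Y$, $|G|$ and $h^0(A)$.

\begin{lem}\label{lem_Siegel}
Let $S\subset\{1,\dots,k\}$ and $i\notin S$.
Assume that the cosets $y_j+G$ for $j\in S\cup\{i\}$ are distinct at a general point of $Y$.
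Put $t=\theta(|S|+1)$ and $n=gk(k+1)t$.
Then there is a section of $A^t\boxtimes H^n$ on $X\times Y$ which vanishes on $Z_j$ for all $j\in S$ and is not identically zero on $Z_{i,o}$.
\end{lem}

\begin{proof}
Let $R_u$ be the image of $H^0(U,H^u)\to H^0(Y,H^u)$.
We first show that
\begin{equation}\label{eq_growth}
\dim R_{n+t}\leq\Bigl(1+\frac1k\Bigr)\dim R_n .
\end{equation}
Put $d=\dim U=gk$.
Since $H^t$ is basepoint free, it has $d+1$ sections without common zeros.
Their Koszul complex shows that they generate $H^0(U,H^{(j+1)t})$ from $H^0(U,H^{jt})$ for $j\geq d+1$.
Hence $\bigoplus_{u\geq0}R_{(d+1+u)t}$ is a graded module over a polynomial ring in $d+1$ variables, generated in degree $u=0$.
The Hilbert function $\varphi$ of any such module satisfies
\[
(u+1)\varphi(u+1)\leq(u+d+1)\varphi(u).
\]
To see this, pass to an initial module, which reduces us to the quotient by a monomial ideal.
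The left side is the sum of all exponents of all monomials of degree $u+1$ outside the ideal.
Dividing such a monomial by one of its variables gives a monomial of degree $u$ outside the ideal and lowers the exponent of that variable by one.
So the sum is at most $(u+(d+1))\varphi(u)$.
Taking $u+1=kd$ gives \eqref{eq_growth}.

Put $s=|S|$, $V=H^0(A^t)$ and $v=\dim V$.
Let $W_1\subset V\otimes R_n$ be the space of sections vanishing on $Z_j$ for all $j\in S$, and let $W_0\subset W_1$ be the subspace of those which vanish on $Z_i$ as well.

By (A1), the restriction of an element of $V\otimes R_n$ to $Z_{j,\gamma}\simeq Y$ is the pullback of a section of $y_j^*A^t\otimes H^n$ on $U$.
The line bundle $H^t\otimes y_j^*A^{-t}$ is basepoint free, so it has a section which is not identically zero on $f(Y)$.
Multiplication by this section embeds the space of such pullbacks into $R_{n+t}$.
Since $s<k$ and $R_n\neq0$, we obtain from \eqref{eq_growth} that
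\[
\dim W_1\geq v\dim R_n-s|G|\dim R_{n+t}>\bigl(v-(s+1)|G|\bigr)\dim R_n .
\]

On the other hand, Proposition~\ref{prop_points} shows that vanishing on all $Z_j$ with $j\in S\cup\{i\}$ defines a $\C(Y)$-subspace of $V\otimes\C(Y)$ of dimension $v-(s+1)|G|$.
Fix a basis of $V$.
This subspace projects injectively to some set of $v-(s+1)|G|$ coordinates.
The coordinates of an element of $W_0$ lie in $R_n$, so
\[
\dim W_0\leq\bigl(v-(s+1)|G|\bigr)\dim R_n .
\]
Therefore some element of $W_1$ is not identically zero on $Z_{i,\gamma}$ for some $\gamma\in G$.
Its translate by $\gamma$ in the variable $y_0$ has the required properties.
\end{proof}

From now until the end of Section~\ref{sec_vanishing}, we fix integers $q$ and $k$ and set
\begin{equation}\label{eq_constants}
q\geq7g,\qquad K=q^3,\qquad 1\leq k\leq K,\qquad\tau=k+7gq^2\leq2K .
\end{equation}
Call $i,j\in\{1,\dots,k\}$ equivalent if $y_i-y_j$ maps $Y$ into $G$.
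In that case $y_i-y_j$ is constant and $\delta_i^*\cI=\delta_j^*\cI$.
Let $\Lambda$ be a set of representatives, and let $\nu_i$ be the size of the class of $i\in\Lambda$.
Then $\sum_{i\in\Lambda}\nu_i=k$, and the cosets $y_i+G$ for $i\in\Lambda$ are distinct at a general point of $Y$.

\begin{prop}\label{prop_sections}
For each $i\in\Lambda$, there are a nef line bundle $\cF_i$ on $X\times U$ and a section $F_i\in H^0(X\times Y,\cF_i)$ such that
\begin{itemize}
\item[(i)] $F_i$ is a section of $\cF_i\otimes\delta_j^*\cI^{\nu_j}$ for every $j\in\Lambda\setminus\{i\}$,
\item[(ii)] $F_i$ is not identically zero on $Z_{i,o}$,
\item[(iii)] $\tau[y_0]+3gK^3H-\cF_i-(\nu_i+g-1)[y_0-y_i]$ is ample on $X\times U$.
\end{itemize}
\end{prop}

\begin{proof}
We treat large and small multiplicities separately. Set
\[
J=\{j\in\Lambda\setminus\{i\}\mid\nu_j>q\},\qquad
S_w=\{j\in\Lambda\setminus\{i\}\mid w\leq\nu_j\leq q\}\quad(1\leq w\leq q).
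\]
For $j\in J$, put $\rho_j=\nu_j+2g-1$.
By Lemma~\ref{lem_jets}~(ii), there is $s_j\in H^0(\cI^{\nu_j}\otimes A^{\rho_j})$ such that $\delta_j^*s_j$ is not identically zero on $Z_{i,o}$.
Let $F_i$ be the product of the $\delta_j^*s_j$ for $j\in J$ and of the $q$ sections given by Lemma~\ref{lem_Siegel} for $S=S_1,\dots,S_q$.
An index $j\in\Lambda\setminus\{i\}$ with $\nu_j\leq q$ belongs to exactly $\nu_j$ of the sets $S_w$, so (i) holds.
Since $Y$ is irreducible, (ii) holds.
The line bundle of $F_i$ is
\[
\cF_i=(A^t\boxtimes H^{gk(k+1)t})\otimes\bigotimes_{j\in J}(y_0-y_j)^*A^{\rho_j},
\qquad t=\sum_{w=1}^q\theta(|S_w|+1).
\]

It remains to check (iii).
Put $k'=\sum_w|S_w|=k-\nu_i-\sum_{j\in J}\nu_j$.
By \eqref{eq_theta} and the Cauchy--Schwarz inequality,
\[
t\leq k'+q+g\sqrt{2q(q^3+q)}+g^2q\leq k'+4gq^2 .
\]
Put $\rho_i=\nu_i+g-1$.
Since $|J|\leq q^2$, we have
\[
\tau':=t+\sum_{j\in J\cup\{i\}}(\rho_j+1)\leq k+4gq^2+2gq^2+g<\tau .
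\]
In particular, $t$ and all $\rho_j+1$ are at most $2K$.
By \eqref{eq_quadratic},
\[
\cF_i+\rho_i[y_0-y_i]\leq\tau'[y_0]+\bigl(2gK^2(K+1)+4K^2\bigr)H .
\]
The coefficient of $H$ is smaller than $3gK^3$, and (iii) follows.
\end{proof}

\section{An effective vanishing theorem}\label{sec_vanishing}

We keep the notation of Section~\ref{sec_families}.
Fix $P\in\Pic^0(X)$, let $\pi\colon X\times U\to U$ be the projection, and consider the perfect complex
\[
\cK=R\pi_*\Bigl(y_0^*(A^\tau\otimes P)\otimes\bigotimes_{i=1}^k(y_0-y_i)^*\cI\Bigr)
\]
on $U$.
Tensor products are derived in this section, while $\cI^\nu$ still denotes the ordinary power of the ideal.
Our goal is the following statement.

\begin{thm}\label{thm_vanishing}
Let $M$ be a line bundle on $U$ with $M\equiv NH$ for a rational number $N\geq6g^2K^5$.
Then $H^u(U,\cK\otimes M)=0$ for all $u>0$.
\end{thm}

For the induction we need more general coefficients.
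Let $f\colon Y\to U$ be as in Section~\ref{sec_families}, and let $\lambda$ be an integer.
We say that a line bundle $M$ on $Y$ has \emph{level $\lambda$} if
\[
M\equiv\lambda f^*H+\Delta+B,
\]
where $B$ is an ample $\Q$-divisor and $\Delta$ is a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1)$.
This is no condition if $Y$ is a point.
The condition is preserved by decreasing $\lambda$ and by tensoring $M$ with a nef line bundle.
Set
\[
\HH^u(Y,M)=H^u(Y,Lf^*\cK\otimes\omega_Y\otimes M),\qquad
\cM=(A^\tau\otimes P)\boxtimes(\omega_Y\otimes M).
\]
Since $\pi$ and the difference maps are flat, base change gives
\begin{equation}\label{eq_base_change}
\HH^u(Y,M)=H^u(X\times Y,\cG\otimes\cM),\qquad\text{where}\quad
\cG=\bigotimes_{i\in\Lambda}\delta_i^*(\cI^{\otimes\nu_i}).
\end{equation}

\begin{lem}\label{lem_basic}
Let $M$ have level $\lambda$, let $\cE$ be an IT(0) sheaf on $X$, and let $\cP$ be a line bundle on $X\times U$ such that $\cP+\lambda H$ is ample.
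Then
\[
H^u(X\times Y,\delta_i^*\cE\otimes\cP\otimes\omega_Y\otimes M)=0
\]
for $u>0$ and $1\leq i\leq k$.
\end{lem}

\begin{proof}
By the Kawamata--Viehweg vanishing theorem, $\omega_Y\otimes M$ has no higher direct images under $f$, and $\cR=f_*(\omega_Y\otimes M)\otimes H^{-\lambda}$ is IT(0).
Replace the coordinate $y_0$ by $y_0-y_i$ and push forward to $X\times U$.
The group in question becomes $H^u$ of the tensor product of $\cE\boxtimes\cR$ with an ample line bundle.
The sheaf $\cE\boxtimes\cR$ is IT(0) by the K\"unneth formula, so Proposition~\ref{prop_tensor}~(i) applies.
\end{proof}

Put $\lambda_0=3gK^3$ and $c=5gK^4$.

\begin{prop}\label{prop_annihilator}
For every $f\colon Y\to U$, there are a nef line bundle $\cL$ on $U$ with $\cL\leq cH$ and a nonzero section $h\in H^0(Y,\cL)$ such that the multiplication map
\[
h\colon\HH^u(Y,M)\to\HH^u(Y,M\otimes\cL)
\]
is zero for every $u>0$ and every $M$ of level $\lambda_0$.
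\end{prop}

\begin{proof}
Consider a section over $Y$ of a nef line bundle on $U$.
We say that it \emph{kills} a complex $\cE$ on $X\times Y$ if multiplication by it is zero on $H^u(\cE\otimes\cM)$ for all $u>0$ and all $M$ of level $\lambda_0$.
If two sections kill the two outer terms of an exact triangle, then their product kills the middle term.

Let $T_\nu$ be the cone of the multiplication map $\cI^{\otimes\nu}\to\cO_X$.
Its cohomology sheaves have finite length and lie in degrees at most zero, and the one in degree zero is $\cO_X/\cI^\nu$.
Moreover, $T_\nu$ is an iterated extension of the $\nu$ complexes $\cI^{\otimes\ell}\otimes\cO_G$ for $0\leq\ell<\nu$.
Each of these is a direct sum of shifts of skyscraper sheaves $\cO_\gamma$ with $\gamma\in G$.

Put $\cT_i=\delta_i^*T_{\nu_i}$ for $i\in\Lambda$, so that $\cG$ is the tensor product of the complexes $\Cone(\cO\to\cT_i)[-1]$.
Represent each $\cT_i$ by a complex of locally free sheaves and expand this product.
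We obtain an exact triangle
\begin{equation}\label{eq_triangle}
\cG'\to\cG\to\cQ,\qquad\cQ=\Cone\Bigl(\cO\to\bigoplus_{i\in\Lambda}\cT_i\Bigr)[-1],
\end{equation}
in which $\cG'$ is an iterated extension of the complexes
\[
\bigoplus_{S\subset\Lambda,\ |S|=s}\Bigl(\bigotimes_{i\in S}\cT_i\Bigr)[-s]\qquad(2\leq s\leq k).
\]
We kill $\cG'$ and $\cQ$ separately.

\smallskip
\noindent\emph{Step 1: the complex $\cG'$.}
Let $i<j$ be in $\Lambda$.
By Lemma~\ref{lem_jets}~(ii), there is a section of $\cI\otimes A^{2g}$ whose pullback $d_{ij}$ by $y_i-y_j\colon Y\to X$ is nonzero.
For $\gamma,\gamma'\in G$, the complex $\delta_i^*\cO_\gamma\otimes\delta_j^*\cO_{\gamma'}$ is the pushforward of $L(y_i-y_j)^*\cO_{\gamma'-\gamma}$ under $Y\simeq Z_{i,\gamma}\subset X\times Y$.
Multiplication by $d_{ij}$ on this complex is zero in the derived category, because it is induced by the zero map $\cO_{\gamma'-\gamma}\to\cO_{\gamma'-\gamma}\otimes A^{2g}$.
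It follows that $d_{ij}^{\nu_i\nu_j}$ kills the tensor product of $\cT_i\otimes\cT_j$ with any perfect complex.
Hence
\[
h'=\Bigl(\prod_{i<j}d_{ij}^{\nu_i\nu_j}\Bigr)^k
\]
kills $\cG'$.
By \eqref{eq_quadratic}, the line bundle of $d_{ij}$ is at most $4gH$.
Since $\sum_{i<j}\nu_i\nu_j\leq k^2/2$, the line bundle of $h'$ is at most $2gK^3H$.

\smallskip
\noindent\emph{Step 2: the complex $\cQ$.}
Let $M$ have level $\lambda_0$.
The line bundle $\cM$ has no higher cohomology, by the K\"unneth formula and Kawamata--Viehweg vanishing.
By Lemma~\ref{lem_basic}, neither has $\delta_i^*\cE\otimes\cM$ for a sheaf $\cE$ of finite length.
Applying this to the cohomology sheaves of $T_{\nu_i}$, we find that $H^u(\cQ\otimes\cM)=0$ for $u\geq2$ and that
\begin{equation}\label{eq_coker}
H^1(\cQ\otimes\cM)=\coker\Bigl(H^0(\cM)\to\bigoplus_{i\in\Lambda}H^0\bigl(\delta_i^*(\cO_X/\cI^{\nu_i})\otimes\cM\bigr)\Bigr).
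\end{equation}

Fix $i\in\Lambda$ and take $\cF_i$ and $F_i$ as in Proposition~\ref{prop_sections}.
Let $\cL_i$ be the restriction of $\cF_i$ to $\{y_0=y_i\}\simeq U$, and let $h_i\in H^0(Y,\cL_i)$ be the restriction of $F_i$ to $Z_{i,o}$.
Then $h_i\neq0$ and $\cL_i$ is nef.
Restricting the class in Proposition~\ref{prop_sections}~(iii), we get
\[
\cL_i\leq(\tau+3gK^3)H\leq4gK^3H .
\]
For $\gamma\in G$, define $F_{i,\gamma}(y_0,y)=F_i(y_0-\gamma,y)$.
This is a section of a translate $\cF_{i,\gamma}\equiv\cF_i$, and it still has property (i) of Proposition~\ref{prop_sections}.
On $Z_{i,\gamma}$, the pair $(\cF_{i,\gamma},F_{i,\gamma})$ restricts to $(\cL_i,h_i)$.
Thus $\cM_\gamma=\cM\otimes\cL_i\otimes\cF_{i,\gamma}^{-1}$ and $\cM$ have the same restriction to $Z_{i,\gamma}$.

Let $0\leq\ell<\nu_i$, and let $\phi$ be an element of the $i$-th summand in \eqref{eq_coker} which is a section of $\delta_i^*(\cI^\ell/\cI^{\nu_i})\otimes\cM$.
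Its image in $\delta_i^*(\cI^\ell/\cI^{\ell+1})\otimes\cM$ is a sum of sections $\phi_\gamma$ supported on the $Z_{i,\gamma}$.
We regard $\phi_\gamma$ as a section of $\delta_i^*(\cI^\ell/\cI^{\ell+1})\otimes\cM_\gamma$ which is zero on the other components of $Z_i$.
We have
\[
H^1(\delta_i^*\cI^{\ell+1}\otimes\cM_\gamma)=0 .
\]
Indeed, we may apply Lemma~\ref{lem_basic} with $\cE=\cI^{\ell+1}\otimes A^{\nu_i+g-1}$, which is IT(0) by Lemma~\ref{lem_jets}~(i), and with
\[
\cP\equiv\tau[y_0]+\cL_i-\cF_i-(\nu_i+g-1)[y_0-y_i],
\]
for which $\cP+\lambda_0H$ is ample by Proposition~\ref{prop_sections}~(iii).
So $\phi_\gamma$ lifts to a global section $\tilde\phi_\gamma$ of $\delta_i^*\cI^\ell\otimes\cM_\gamma$.
The section
\[
\sum_{\gamma\in G}F_{i,\gamma}\,\tilde\phi_\gamma\in H^0(\cM\otimes\cL_i)
\]
vanishes modulo $\delta_j^*\cI^{\nu_j}$ for all $j\in\Lambda\setminus\{i\}$, and it agrees with $h_i\phi$ modulo $\delta_i^*\cI^{\ell+1}$.
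Therefore, in the cokernel \eqref{eq_coker} for $M\otimes\cL_i$, the class of $h_i\phi$ is represented by a section of $\delta_i^*(\cI^{\ell+1}/\cI^{\nu_i})\otimes\cM\otimes\cL_i$ in the $i$-th summand.

Since $M\otimes\cL_i$ again has level $\lambda_0$, we can repeat this argument.
We conclude that $h_i^{\nu_i}$ annihilates the image of the $i$-th summand in \eqref{eq_coker}.
Hence $h''=\prod_{i\in\Lambda}h_i^{\nu_i}$ kills $\cQ$.
Its line bundle is at most $4gK^4H$.

\smallskip
By \eqref{eq_triangle}, the section $h=h'h''$ kills $\cG$.
Since $2gK^3+4gK^4\leq c$, the proposition follows from \eqref{eq_base_change}.
\end{proof}

The divisor of $h$ may have components of very large multiplicity.
The next argument shows that this costs no additional positivity.

\begin{prop}\label{prop_induction}
If $M$ has level $\lambda_0+c\dim Y$, then $\HH^u(Y,M)=0$ for all $u>0$.
\end{prop}

\begin{proof}
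We use induction on $\dim Y$.
Take $\cL$ and $h$ as in Proposition~\ref{prop_annihilator}.
If $Y$ is a point, multiplication by $h$ is an isomorphism, and we are done.

Assume $\dim Y>0$, put $\lambda=\lambda_0+c\dim Y$, and write $M\equiv\lambda H+\Delta+B$ as in the definition of level.
Since $cH-\cL$ is nef, $M\otimes\cL^{-1}$ has level $\lambda-c\geq\lambda_0$.
So the map
\begin{equation}\label{eq_h}
h\colon\HH^u(Y,M\otimes\cL^{-1})\to\HH^u(Y,M)
\end{equation}
is zero for $u>0$.
It remains to show that it is surjective.

Let $D$ be the divisor of $h$.
We first reduce to the case where $\Delta+D$ has simple normal crossing support.
Let $\sigma\colon Y'\to Y$ be a log resolution of $\Delta+D$ obtained by blowing up smooth centers.
Define $\Gamma$ and $M'$ by
\[
K_{Y'}+\Gamma=\sigma^*(K_Y+\Delta),\qquad
\omega_{Y'}\otimes M'=\sigma^*(\omega_Y\otimes M)\otimes\cO(-\lfloor\Gamma\rfloor).
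\]
Local vanishing gives $R\sigma_*\cO(-\lfloor\Gamma\rfloor)=\cJ(\Delta)=\cO_Y$, so replacing $(Y,M)$ by $(Y',M')$ does not change the map \eqref{eq_h}.
Moreover $M'\equiv\lambda H+\{\Gamma\}+\sigma^*B$, where $\{\Gamma\}$ is the fractional part.
The class $\sigma^*B$ is the sum of an ample class and an effective exceptional divisor with arbitrarily small coefficients.
Hence $M'$ has level $\lambda$, with a boundary whose union with $\sigma^*D$ has simple normal crossings.
This completes the reduction.

As $s$ increases from $0$ to $1$, the divisor $\lfloor\Delta+sD\rfloor$ increases from $0$ to $D$, with finitely many jumps at rational values of $s$.
At each jump, add the new components one at a time.
We obtain integral divisors $0=D_0,D_1,\dots,D_n=D$ and rational numbers $s_j\in(0,1]$ with the following properties:
$E_j=D_j-D_{j-1}$ is a smooth prime divisor, and
\[
\Delta_j=\Delta+s_jD-D_j
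\]
has coefficients in $[0,1]$ and does not contain $E_j$.
Put $M_j=M(-D_j)|_{E_j}$. Then
\[
M_j\equiv\Bigl((\lambda-c)H+\Delta_j+\bigl(B+cH-s_j\cL\bigr)\Bigr)\Big|_{E_j}.
\]
The class $B+cH-s_j\cL$ is ample, and $\Delta_j|_{E_j}$ has simple normal crossing support.
Moving a small multiple of $\Delta_j$ into the ample part makes its coefficients smaller than one.
So $M_j$ has level $\lambda-c=\lambda_0+c\dim E_j$, and $\HH^u(E_j,M_j)=0$ for $u>0$ by induction.

By adjunction, we have exact sequences
\[
0\to\omega_Y\otimes M(-D_j)\to\omega_Y\otimes M(-D_{j-1})\to\omega_{E_j}\otimes M_j\to0 .
\]
Tensoring with $Lf^*\cK$, we see that $\HH^u(Y,M(-D_j))\to\HH^u(Y,M(-D_{j-1}))$ is surjective for $u>0$.
The composite of these maps is \eqref{eq_h}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_vanishing}]
We have $\lambda_0+c\dim U\leq3gK^3+5g^2K^5<N$.
Apply Proposition~\ref{prop_induction} to the identity map of $U$, whose canonical bundle is trivial.
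\end{proof}

\section{On property $(N_p)$}\label{sec_Np}

We now return to an arbitrary ample line bundle $L$ on $X$.

\begin{proof}[Proof of Theorem~\ref{thm_kernel}]
Since $\ep(L)>2g$, the line bundle $L$ is very ample by Theorem~\ref{thm_known}~(1).

\smallskip
\noindent(1)
Choose a rational number $N$ such that
\[
6g^2q^{15}\leq N<\ep(L),\qquad xN\geq\Bigl(1+\frac{7g}{q}\Bigr)k+7gq^2 .
\]
We claim that
\begin{equation}\label{eq_block}
M_L^{\otimes j}\Bigl\langle\frac{j+7gq^2}{N}\,l\Bigr\rangle\ \text{ is IT(0) for }1\leq j\leq q^3 .
\end{equation}
Take a positive integer $b$ such that $b/N$ is an integer, and set $A=L^{b^2/N}$ and $G=\ker\mu_b$.
Since $A$ is a $b$-th power, (A1) holds.
Since $A\equiv\frac1N\mu_b^*L$, $\cI_G=\mu_b^*\cI_o$ and $\ep(L)>N$, (A2) holds as well.

Put $\tau=j+7gq^2$.
For $P\in\Pic^0(X)$, consider the complex
\[
\cR=\bigl((A^\tau\otimes P)\boxtimes L^{\boxtimes j}\bigr)\otimes\bigotimes_{i=1}^j(by_0-y_i)^*\cI_o
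\]
on $X\times X^j$, where the tensor product is derived.
Its pullback by the isogeny $\mathrm{id}_X\times\mu_b$ is
\[
\bigl((A^\tau\otimes P)\boxtimes(\mu_b^*L)^{\boxtimes j}\bigr)\otimes\bigotimes_{i=1}^j(y_0-y_i)^*\cI_G .
\]
This has no cohomology in positive degrees, by Theorem~\ref{thm_vanishing} with $j$ in place of $k$ and $M=(\mu_b^*L)^{\boxtimes j}\equiv NH$.
The same holds for $\cR$, which is a direct summand of the pushforward of its pullback.

On $X\times X$, the derived pushforward of $(y_0-y_1)^*\cI_o\otimes y_1^*L$ by $y_0$ is $M_L$.
By flat base change and the K\"unneth formula, it follows that
\[
Ry_{0*}\cR=\mu_b^*M_L^{\otimes j}\otimes A^\tau\otimes P .
\]
Hence $\mu_b^*M_L^{\otimes j}\otimes L^{\tau b^2/N}$ is IT(0), which is \eqref{eq_block}.

Now divide the $k$ factors of $M_L^{\otimes k}$ into $\lceil k/q^3\rceil$ groups of size at most $q^3$.
By \eqref{eq_block} and Proposition~\ref{prop_tensor}~(i), $M_L^{\otimes k}\langle x'l\rangle$ is IT(0) for
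\[
x'=\frac{k+7gq^2\lceil k/q^3\rceil}{N}\leq x .
\]
Therefore $M_L^{\otimes k}\langle xl\rangle$ is IT(0).

\smallskip
\noindent(2)
Evaluation at $o$ defines a map $M_L\subset H^0(L)\otimes\cO_X\to\cO_X$.
Its image is the ideal of the fiber through $o$ of the morphism defined by $|L|$.
This ideal is $\cI_o$, since $L$ is very ample.
Thus, on the blow-up $\sigma$ of $o$, the line bundle $\cO(-kE)$ is a quotient of $\sigma^*M_L^{\otimes k}$.
Write $x=a/b$.
The bundle $\mu_b^*M_L^{\otimes k}\otimes L^{ab}$ is nef by Proposition~\ref{prop_tensor}~(ii).
It follows that $x\sigma^*L-kE$ becomes nef after the finite base change $\mu_b$, and so it is nef.
This means that $x\,\ep(L)\geq k$.
\end{proof}

Combining Theorem~\ref{thm_kernel}~(1) with Proposition~\ref{prop_criterion}, we see that $L$ satisfies $(N_p^r)$ whenever there is an integer $q\geq7g$ such that
\begin{equation}\label{eq_final}
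\ep(L)>6g^2q^{15}\qquad\text{and}\qquad
(r+1)\,\ep(L)>\Bigl(1+\frac{7g}{q}\Bigr)(p+1)+7gq^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
It suffices to prove (2).
Take $q=\lceil7g/\eta\rceil$, so that $7g\leq q\leq8g/\eta$ and $7g/q\leq\eta$.
Then
\[
2+7gq^2\leq6g^2q^{15}\leq(8g)^{17}\eta^{-15},
\]
and the hypothesis implies both inequalities in \eqref{eq_final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_conj}]
By \eqref{eq_m_ep}, we have $\ep(A^n)\geq n\cdot m(A)$.
So (1) follows from Theorem~\ref{thm_main}.

For (2), we may assume $2\leq m\leq p$ by Theorem~\ref{thm_PP}.
If $m(A)\geq m$ and $n\geq p+3-m$, then
\[
\ep(A^n)\geq m(p+3-m)=2(p+1)+(m-2)(p+1-m)\geq2(p+1).
\]
Take $q=8g$ and $r=0$.
For $p\geq(8g)^{17}$, we have
\[
2(p+1)>6g^2(8g)^{15}\qquad\text{and}\qquad 2(p+1)>\frac{15}{8}(p+1)+448g^3 .
\]
Hence \eqref{eq_final} holds for $L=A^n$.
\end{proof}

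\begin{rem}\label{rem_error}
For $p\geq6g^2(7g)^{15}$, take the largest integer $q$ with $6g^2q^{15}\leq p$ in \eqref{eq_final}.
For smaller $p$, use Theorem~\ref{thm_known}~(1).
We obtain a constant $C_g$, depending only on $g$, such that $L$ satisfies $(N_p)$ whenever
\[
\ep(L)>p+C_g\,(p+1)^{14/15}.
\]
\end{rem}

The following standard example shows that the leading term $p$ cannot be improved.

\begin{ex}\label{ex_sharp}
Let $p\geq1$ and $(X,L)=(C,L_C)\times(X',L')$, where $C$ is an elliptic curve, $\deg L_C=p+2$, and $L'$ is very ample with $\ep(L')\geq p+2$.
Then $\ep(L)=p+2$.
In the embedding by $|L|$, the curve $C\times\{o\}$ spans a linear space of dimension $p+1$ which meets $X$ only in this curve.
A general hyperplane in that space has dimension $p$ and meets $X$ in exactly $p+2$ points.
Hence $L$ does not satisfy $(N_p)$, by \cite[Theorem 1.1]{EGHP05}.
\end{ex}

\end{document}
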